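\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\UEOPL}{\textsf{UEOPL}}
\newcommand{\PUEOPL}{\textsf{PromiseUEOPL}}
\newcommand{\ueopl}{\textsc{UniqueEOPL}}
\newcommand{\plcp}{\textsc{P-LCP}}
\newcommand{\bell}[1]{$#1$-\textsc{Bellman}}
\newcommand{\Valid}{\operatorname{Valid}}
\newcommand{\Next}{\operatorname{Next}}
\newcommand{\myparagraph}[1]{\medskip\noindent\textbf{#1}}

\title{Three Choices are Enough for \UEOPL-Completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the following problem is complete for the class \UEOPL{} (Unique End of Potential Line). Given rational matrices $A,B,C$ and a vector $q$, solve $x=q+\max(Ax,Bx,Cx)$, or show that the equation has two solutions for some other vector $q$. The problem stays complete for the promise class when the solution is guaranteed to be unique for every $q$. Its input contains no circuit, and the P-matrix linear complementarity problem (P-LCP) is equivalent to the case of two choices with $A-B$ nonsingular. It follows that unique sink orientations and $\alpha$-Ham Sandwich cuts reduce to these equations, and that the equations are hard under cryptographic assumptions. We also obtain completeness for a common tangent problem on triangles.
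\end{abstract}

\section{Introduction}

\begin{figure}[htb]
\centering
\begin{tikzpicture}[thick]
\node (plcp) at (-4.8,1) {\plcp};
\node (uso) at (-4.8,0) {\textsc{Grid-USO}};
\node (hs) at (-4.8,-1) {$\alpha$-\textsc{Ham-Sandwich}};
\node (u) at (-1,0) {\ueopl};
\node (b) at (3.6,0) {\bell{3}};
\node (t) at (3.6,-1.4) {Tangent to triangles};
\draw[->] (plcp) -- (u);
\draw[->] (uso) -- (u);
\draw[->] (hs) -- (u);
\draw[->,red] (u) to[bend left=15] node[above]{Sec.~\ref{sec:hard}} (b);
\draw[->,red] (b) to[bend left=15] node[below]{Sec.~\ref{sec:member}} (u);
\draw[<->,red] (b) -- node[right]{Cor.~\ref{cor:tangent}} (t);
\end{tikzpicture}
\caption{Reductions between the promise problems. The red ones are proved here.}
\label{fig:overview}
\end{figure}

This paper is about one system of equations,
\begin{equation}\label{eq:intro}
x=q+\max(Ax,Bx,Cx),
\end{equation}
where $A,B,C$ are square matrices and the maximum is taken in each coordinate. We determine the complexity of solving it when it has exactly one solution for every $q$. Figure~\ref{fig:overview} places the result among known reductions. It has two aspects.
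\begin{itemize}
\item \textbf{A complete problem without circuits.} Solving \eqref{eq:intro} is \UEOPL-complete, although an instance consists only of three matrices and a vector.
\item \textbf{A narrow gap to the P-LCP.} The promise forces the matrices that actually occur as linear pieces to have determinants of one sign. Asking the same of all formal choices of rows gives the \plcp.
\end{itemize}

\myparagraph{The class UEOPL.}
Fearnley, Gordon, Mehta and Savani~\cite{FGMS} introduced \UEOPL{} for search problems whose solution is the end of a single path with an increasing potential. The class contains the \plcp, sink finding in unique sink orientations (USOs) of cubes and grids~\cite{FGMS,BM}, and the $\alpha$-Ham Sandwich problem~\cite{CCM}. Complete problems have been scarce. The known natural one is One-Permutation Discrete Contraction (OPDC)~\cite{FGMS}, whose input is a collection of Boolean circuits. Finding another is a goal named by Borzechowski, Fearnley, Gordon, Savani, Schnider and Weber~\cite{Two}.

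\myparagraph{Bellman equations.}
Borzechowski et al.~\cite{Two} study equations of the form used for stochastic games, but with arbitrary matrices. They attach rewards to the \emph{actions} and promise a unique solution for all rewards. The resulting problem is equivalent to the \plcp, and their reduction for generalized P-LCPs shows that more than two choices add no power. Equation~\eqref{eq:intro} attaches rewards to the \emph{states}: all three choices in row $i$ share the reward $q_i$.

\myparagraph{Three choices are enough for completeness.}
Our main result (Theorem~\ref{thm:main}) is that, with rewards on states, three choices capture all of \UEOPL. It holds for the promise problem, and also for the total problem in which two points with the same image under $x\mapsto x-\max(Ax,Bx,Cx)$ are accepted as an answer. So \UEOPL{} is the class of a familiar topological principle: an injective, positively homogeneous, piecewise-linear map $\R^n\to\R^n$ is surjective.

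The main difficulty is that the hard instance must be injective on all of $\R^n$. If a circuit is written as a system of equations, then varying $q$ adds an arbitrary error to every gate, and injectivity must survive every such pattern of errors. We use the third choice to read the error of a gate exactly. When the errors are large, a penalty term overrides the circuit.

We do not settle the complexity of the \plcp{} itself.

\myparagraph{Related work.}
Inverting a piecewise-linear homeomorphism is a classical problem from the theory of resistive networks~\cite{Kat,FK}, and our membership proof follows Katzenelson's path. Determinant criteria for bijectivity, and their relation to P-matrices, appear in~\cite{Sch,GS,GBRS}. The registers in our hardness proof are taken from the reduction to OPDC in~\cite{FGMS}, which is a pebbling argument in the spirit of Bennett~\cite{Ben}. Adding variables to simplify a map while keeping it invertible is familiar from the degree reduction of Bass, Connell and Wright~\cite{BCW}.

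Several recent papers prove hardness results based on this class. The Jordan curve problem is \UEOPL-hard~\cite{HMR}, and Tarski fixed points are hard under subexponential reductions~\cite{BFHS}. Computing the equilibrium of a bimatrix game that has only one is complete for a class containing \PUEOPL~\cite{GGH}. These papers do not place their problems in \UEOPL.

\myparagraph{Paper overview.}
Section~\ref{sec:problem} defines the problem and compares it with the \plcp. Section~\ref{sec:member} proves membership and Section~\ref{sec:hard} proves hardness. Section~\ref{sec:cons} derives the consequences.

\section{The Problem: \bell{k}}\label{sec:problem}

All norms are maximum norms. We first recall the problem that defines \UEOPL.

\begin{definition}[\cite{FGMS}] \ueopl
\begin{description}
\item[Input:] Circuits $S,P\colon\{0,1\}^m\to\{0,1\}^m$ and $V\colon\{0,1\}^m\to\{0,\dots,2^\ell-1\}$ with $P(0^m)=0^m\ne S(0^m)$ and $V(0^m)=0$.
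\item[Output:] One of the following.
\begin{itemize}
\item[(U1)] A string $v$ with $P(S(v))\ne v$.
\item[(UV1)] A string $v\neq S(v)$ with $P(S(v))=v$ and $V(S(v))\le V(v)$.
\item[(UV2)] A string $v\ne0^m$ with $S(P(v))\ne v$.
\item[(UV3)] Strings $v\ne w$ with $v\ne S(v)$ and $w\ne S(w)$, such that $V(v)=V(w)$ or $V(v)<V(w)<V(S(v))$.
\end{itemize}
\end{description}
\end{definition}

The last three types are \emph{violations}. The class \UEOPL{} consists of the problems that reduce to \ueopl{} in polynomial time. The class \PUEOPL{} is defined in the same way from the instances without violations. A reduction is \emph{promise-preserving} if it maps instances without violations to instances without violations.

\begin{definition} \bell{k}
\begin{description}
\item[Input:] Matrices $A^1,\dots,A^k\in\Q^{n\times n}$ and a vector $q\in\Q^n$. They define the map $F(x)=x-\max(A^1x,\dots,A^kx)$.
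\item[Output:] A point $x\in\Q^n$ with $F(x)=q$, or, as a violation, a \emph{collision}: points $x\ne x'$ in $\Q^n$ with $F(x)=F(x')$.
\end{description}
\end{definition}

Since the pieces of $F$ are rational, there is no rational collision exactly when $F$ is injective. In that case $F$ is a bijection. Its image is open by invariance of domain, and closed because homogeneity gives $\|F(x)\|\ge c\|x\|$ for some $c>0$. The promise version of \bell{k} therefore assumes that the equation has exactly one solution for every $q$.

\begin{theorem}\label{thm:main}
For every $k\ge3$, \bell{k} and \ueopl{} are equivalent under promise-preserving polynomial-time reductions. Hence \bell{3} is \UEOPL-complete, and its promise version is \PUEOPL-complete.
\end{theorem}

We need some notation for the linear pieces of $F$. Let $\mathcal H$ be the set of hyperplanes $\{x:(A^jx)_i=(A^{j'}x)_i\}$, over all $i,j,j'$ for which the two rows differ. A \emph{chamber} is a component of the complement of these hyperplanes, and we encode it by its sign vector. A \emph{representative} is a matrix whose $i$-th row, for each $i$, is the $i$-th row of some $I-A^j$. On the closure of a chamber $C$, the map $F$ is given by a representative $J_C$. The next fact is standard.

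\begin{lemma}\label{lem:fold}
A collision can be computed in polynomial time from a chamber $C$ with $\det J_C=0$, or from two adjacent chambers $C,C'$ with $\det J_C\cdot\det J_{C'}<0$.
\end{lemma}
\begin{proof}
In the first case, take two points of $C$ that differ by a kernel vector. In the second case, $J_C$ and $J_{C'}$ agree on the hyperplane $H$ between the chambers. So $T=J_C^{-1}J_{C'}$ fixes $H$ pointwise. It has negative determinant, so it swaps the two sides of $H$. If $x'\in C'$ is close to a relative interior point of the common wall, then $Tx'\in C$ and $F(Tx')=F(x')$. In both cases the points can be found by linear programming.
\end{proof}

Thus, if $F$ is injective, all matrices $J_C$ have nonzero determinants of one sign. Call an instance \emph{fully coherent} if this is true of all $k^n$ representatives. This is the known condition for unique solvability when every choice has its own reward~\cite{GS}. The following proposition restates known facts in our notation.

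\begin{proposition}\label{prop:plcp}
The \plcp{} is polynomial-time equivalent to \bell{k} on fully coherent instances, for every $k\geq 2$. It is also equivalent to the promise version of \bell{2} with $A^1-A^2$ nonsingular.
\end{proposition}
\begin{proof}
Put $N^j=I-A^j$ and $z=N^1x-q$. For a fully coherent instance, $F(x)=q$ becomes $\min(z,w^2,\dots,w^k)=0$, where $w^j=N^j(N^1)^{-1}(z+q)-q$. This is a generalized LCP. Every principal minor of a representative submatrix equals the determinant of a representative divided by $\det N^1$, and is therefore positive. Such generalized LCPs reduce to the \plcp~\cite{Two}.

If $k=2$ and $A^1-A^2$ is nonsingular, then every representative occurs on a chamber. By Lemma~\ref{lem:fold}, injectivity then implies full coherence.

Conversely, let $(M,q')$ be a \plcp. Scale $M$ so that $M-I$ is nonsingular, and take $A^1=0$, $A^2=I-M$ and $q=(M-I)^{-1}q'$. Then $F(x)=q$ says that $z=x-q$ satisfies $\min(z,Mz+q')=0$. The same computation for other $q$ shows that $F$ is bijective. The determinants of the representatives are the principal minors of $M$.
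\end{proof}

\section{\bell{k} to \ueopl}\label{sec:member}

We follow the preimage of a line segment that ends in $q$.

\begin{theorem}\label{thm:member}
There is a promise-preserving polynomial-time reduction from \bell{k} to \ueopl.
\end{theorem}
\begin{proof}
\emph{The segment.} For chambers $C$ and distinct $H,H'\in\mathcal H$, consider the proper subspaces
\begin{equation}\label{eq:bad}
J_C(H)\qquad\text{and}\qquad J_C(H\cap H')+\R q.
\end{equation}
Consider also their preimages under all nonsingular representatives, and the members of $\mathcal H$. By Cramer's rule, we can compute a polynomially bounded $B$ such that each of these subspaces is orthogonal to a nonzero integer vector of norm at most $2^B$. For $\varepsilon=2^{-B-2}$, the point $x^0=(1,\varepsilon,\dots,\varepsilon^{n-1})$ lies in none of them.

Let $C_0$ be the chamber of $x^0$. If $J_{C_0}$ is singular, Lemma~\ref{lem:fold} solves the instance. Otherwise $F(x^0)$ avoids all subspaces in \eqref{eq:bad}. For nonsingular $J_C$, put
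\[
x_C(\tau)=J_C^{-1}\bigl((1-\tau)F(x^0)+\tau q\bigr).
\]
Then $x_C(0)$ lies on no hyperplane of $\mathcal H$, and for $\tau<1$ the point $x_C(\tau)$ lies on at most one.

\emph{Vertices.} Call $C$ \emph{live} if $\det J_C$ has the sign of $\det J_{C_0}$ and the set $\{\tau\in(0,1):x_C(\tau)\in C\}$ is nonempty. This set is an interval $(\alpha_C,\beta_C)$. We can test liveness and compute the interval from the sign vector. All endpoints have denominators at most some computable $D$ of polynomial bit length. The chamber $C_0$ is live and $\alpha_{C_0}=0$. If two distinct live chambers have a common $\tau$ in their intervals, then $x_C(\tau)$ and $x_{C'}(\tau)$ form a collision.

\emph{Edges.} Let $C$ be live. If $\beta_C=1$, then $F(x_C(1))=q$. Otherwise $x_C$ leaves $C$ at time $\beta_C$ by crossing a single hyperplane $H$ into an adjacent chamber $C'$. If $\det J_{C'}$ is zero or has the other sign, Lemma~\ref{lem:fold} gives a collision. If it has the same sign, then $J_{C'}^{-1}J_C$ fixes $H$ pointwise and preserves its sides. So $x_{C'}$ crosses $H$ at the same time, at the same point and in the same direction as $x_C$. Hence $C'$ is live and $\alpha_{C'}=\beta_C$, and we call $C'$ the successor of $C$.

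If $\alpha_C>0$, the same argument at time $\alpha_C$ gives a collision or a predecessor. Successor and predecessor are inverse to each other.

\emph{The instance.} If $C_0$ has no successor, we have already solved the problem. Otherwise relabel the sign vectors so that $C_0$ is the zero string. Let $S$ and $P$ return the successor and the predecessor where these exist, and their input elsewhere. Put $V(C)=\lfloor D^2\alpha_C\rfloor$ on live chambers and $V=0$ elsewhere. Distinct endpoints differ by at least $D^{-2}$, so $V$ orders the live chambers exactly as $\alpha$ does.

A solution of type (U1) is a live chamber without a successor, which gives a solution of $F(x)=q$ or a collision. Type (UV1) does not occur. Type (UV2) is a live chamber $C\ne C_0$ without a predecessor. If $\alpha_C>0$ we get a collision as above, and if $\alpha_C=0$ its interval overlaps that of $C_0$. Type (UV3) gives two overlapping intervals. Every violation thus yields a collision, so the reduction is promise-preserving.
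\end{proof}

\section{\ueopl{} to \bell{3}}\label{sec:hard}

\subsection{Two Preparations}

Call a map $G\colon\R^n\to\R^n$ \emph{ternary} if each coordinate is a rational linear combination of maxima of three rational linear forms. The forms need not be distinct.

\begin{lemma}\label{lem:normal}
Finding a preimage or a collision of a ternary map reduces to \bell{3}, and the reduction preserves injectivity.
\end{lemma}
\begin{proof}
Write $G(X)=Q\mu(X)$, where $\mu(X)$ lists the maxima. Define
\[
F(X,Y)=(QY,\;Y-\mu(X)).
\]
Each coordinate of $F$ is a minimum of three linear forms, so $F$ has the required shape. We have $F(X,Y)=(q,0)$ exactly when $Y=\mu(X)$ and $G(X)=q$. Since $QY=G(X)+Q(Y-\mu(X))$, a collision of $F$ has $G(X)=G(X')$. It also has $X\neq X'$, because $X=X'$ would force $Y=Y'$.
\end{proof}

Next we index the line by time, as in the Sink-of-Verifiable-Line problem~\cite{BPR}. Given a circuit $\Valid$, we say that $v$ is \emph{valid at time} $i\in\{0,\dots,2^\ell-1\}$ if $\Valid(v,i)=1$. A \emph{clash} is a pair of distinct strings that are valid at the same time.

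\begin{lemma}\label{lem:line}
Given an instance of \ueopl, in polynomial time we can either solve it or build circuits $\Valid$ and $\Next$ with the following properties.
\begin{enumerate}
\item The string $0^m$ is valid at time $0$. If $v$ is valid at time $i<2^\ell-1$, then $\Next(v,i)$ is valid at time $i+1$.
\item A solution can be computed from a string valid at time $2^\ell-1$, or from a clash.
\item If the instance has no violations, then there is no clash.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $v$ \emph{active} if $S(v)\ne v$, $P(S(v))=v$ and $V(S(v))>V(v)$. If $0^m$ is not active, it is a solution, so assume that it is. Call an active $v$ \emph{last} if $w=S(v)$ is not active. Such a $w$ is a solution. Indeed, if it is not of type (U1), then $P(S(w))=w\ne P(w)$. So $S(w)\ne w$, and $w$ is of type (UV1).

Declare $v$ valid at time $i$ if $v$ is active, $V(v)\le i$, and either $v$ is last or $i<V(S(v))$. Let $\Next(v,i)=S(v)$ if $v$ is not last and $V(S(v))=i+1$, and let $\Next(v,i)=v$ otherwise. The first property follows directly.

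A string valid at time $2^\ell-1$ is last. If neither string of a clash is last, we can name them so that $V(v)\le V(w)\le i<V(S(v))$, which is of type (UV3). This proves the second property.

Suppose there are no violations, and let $v\ne0^m$ be active. As (UV2) and (UV1) are excluded, $P(v)$ is active, has successor $v$, and has smaller potential. Repeating this step must lead to $0^m$. So the active strings form a single path from $0^m$, and their intervals of validity are disjoint.
\end{proof}

\subsection{Warm-Up: A Deep Injective Map}

This subsection is only motivation. We use registers $r_1,\dots,r_\ell\in\R^m$, arranged like the digits of a binary counter as in~\cite{FGMS}. Register $t$ has a target: the string valid at a time $i_t$, where $i_t$ is determined by which higher registers hold their own targets. The target depends only on the higher registers, but it is hard to compute from them. It is easy to compute if register $t$ already holds it. If not, it is easy to compute once all lower registers hold their targets, since one of the registers then holds the preceding string.

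Consider the map with coordinates $r_t-p_t$. Here $p_t$ is the target if $r_k-p_k$ is small for all $k<t$, and $p_t$ fades to zero otherwise. This map is easy to evaluate. It is also injective. Its value reveals which of the $p_t$ have faded, and then $r_\ell,r_{\ell-1},\dots,r_1$ are determined in turn.

The map is computed by a deep circuit. To make it ternary we give every gate its own variable and equation, which introduces gate errors. We build the circuit with margins, so that the argument above survives small errors. Large errors switch on a steep term in the register equations. We do this from the top level downwards, so that at most one level is partly affected.

\subsection{The Circuit}

Our variables are $X=(h,r,y)$. The scalar $h$ stands for the constant $1$, the vector $r$ contains the registers, and $y$ has one entry for each gate. A \emph{wire} is a rational linear form in $X$. A \emph{gate} $g$ applies $\mathrm{op}_g\in\{\min,\max\}$ to two wires $\omega_g,\omega'_g$ that involve only $h$, $r$ and earlier gates. Its \emph{error} is
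\[
e_g(X)=y_g-\mathrm{op}_g(\omega_g,\omega_g').
\]
The vector $y$ is determined by $h$, $r$ and $e$. We write all formulas for $h=1$; a constant $c$ is implemented by the wire $ch$. Boolean circuits are evaluated on $[0,1]$ using $\min$, $\max$ and $u\mapsto1-u$. This is correct on Boolean inputs and always gives values in $[0,1]$.

\myparagraph{Reading the registers.}
Let $[u]=\min(1,\max(0,u))$. For $z\in\R^m$ define
\[
\rho(z)_j=[2z_j-\tfrac12],\qquad
\kappa(z)=\Bigl[1-4\max_j\min(|z_j|,|z_j-1|)\Bigr].
\]
If $\kappa(z)>0$, then $\rho(z)$ is the Boolean string nearest to $z$, and $\kappa(z)=1-4\|z-\rho(z)\|$. For $t=\ell,\dots,1$ define
\begin{align*}
i_t&=(b_\ell,\dots,b_{t+1},1,0,\dots,0),&
\gamma_t&=\min\bigl(\kappa(r_t),\Valid(\rho(r_t),i_t)\bigr),\\
b_t&=\bigl[\tfrac12+8\ell(\gamma_t-\tfrac12)\bigr],&
a_t&=\min\bigl(\{1\}\cup\{8\ell\,|\gamma_k-\tfrac12|-2t:k>t\}\bigr).
\end{align*}
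Here $i_t$ is a list of $\ell$ binary digits, and $i_t-1$ denotes $(b_\ell,\dots,b_{t+1},0,1,\dots,1)$. The gates for $a_t$ and for $b_{t+1},\dots,b_\ell$ read only the registers above $t$. If $a_t>-1$, then $b_{t+1},\dots,b_\ell$ are Boolean, so $i_t$ is an integer.

\myparagraph{Finding the targets.}
Put $r_{\ell+1}=0^m$. The \emph{candidates} at level $t$ are the following pairs of a confidence $c$ and a vector $v$. The first is $(\gamma_t,\rho(r_t))$. The others are
\[
\Bigl(\min\bigl(\kappa(r_k),\Valid(\rho(r_k),i_t-1)\bigr),\ \Next(\rho(r_k),i_t-1)\Bigr),\qquad k=1,\dots,\ell+1.
\]
If the digits of $i_t$ are Boolean and $c>0$, then $v$ is a string valid at time $i_t$. We then say that $r$ \emph{exposes} $v$ at level $t$. Given a rational $r$, all exposed strings and their times can be listed in polynomial time. Define
\[
d_{t,j}=12\max_{(c,v)}\min(c,v_j)-1,
\]
where the maximum is over the candidates at level $t$.

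The symbols $a_t,b_t,\gamma_t,d_{t,j}$ always denote these exact functions of $r$. We write $\tilde a_t$ and $\tilde d_{t,j}$ for the wires that compute $a_t$ and $d_{t,j}$ when all errors vanish.

\myparagraph{The outputs.}
For $t=1,\dots,\ell$ in turn we add gate variables $p_t\in\R^m$. Let
\[
o_t=2-4^{t+2}\max_{k<t}\|r_k-p_k\|,\qquad o_1=2.
\]
Let $\tilde o_t$ be the output wire of a subcircuit that computes $o_t$ and reads only $h$ and the wires $r_{k,j}-p_{k,j}$ with $k<t$. We obtain $p_{t,j}$ by three gates that compute $\max(0,\min(\min(\tilde a_t,\tilde o_t),\tilde d_{t,j}))$. If their errors are $e^1_{t,j},e^2_{t,j},e^3_{t,j}$, then
\begin{equation}\label{eq:p}
p_{t,j}=\max\Bigl(0,\ \min\bigl(\min(\tilde a_t,\tilde o_t)+e^1_{t,j},\ \tilde d_{t,j}\bigr)+e^2_{t,j}\Bigr)+e^3_{t,j}.
\end{equation}

The circuit has polynomially many gates, say $N$. Let $W\ge1$ bound the sum of the absolute coefficients of each wire used, and put $L=(2W)^{N+1}$. By induction over the gates, for fixed $h$ every wire is an $L$-Lipschitz function of the inputs and errors on which it depends. The same holds within each subcircuit.

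Put $\eta=1/100$, and call $X$ \emph{accurate} if $h=1$ and $\|e\|\le\eta/L$. At an accurate point, $\tilde a_t$, $\tilde d_{t,j}$ and $\tilde o_t$ are within $\eta$ of $a_t$, $d_{t,j}$ and $o_t$. Hence $-\eta\le p_{t,j}\le1+4\eta$. Define the \emph{amplitude}
\[
\lambda_{t,j}=\max\bigl(0,\ \min(\tilde a_t,\tilde o_t)+e^1_{t,j}+e^2_{t,j}\bigr)\in[0,1+3\eta].
\]
Level $t$ is \emph{open} if $a_t>-1$ and $o_t>-1$, and \emph{closed} otherwise. At a closed level of an accurate point, $\lambda_{t,j}=0$ and $p_{t,j}=e^3_{t,j}$.

\begin{lemma}\label{lem:target}
Let $X$ be accurate, and suppose that the strings exposed by $r$ contain no clash. If level $t$ is open, then $r$ exposes exactly one string $v$ at level $t$, and
\begin{equation}\label{eq:target}
p_{t,j}=v_j\,\lambda_{t,j}+e^3_{t,j}\qquad\text{for all }j.
\end{equation}
If moreover $a_t=1$ and $o_t\ge1$, then $\|p_t-v\|\le4\eta$, and $p_t=v$ when $e=0$.
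\end{lemma}
\begin{proof}
It suffices to find a candidate $(c,v)$ at level $t$ with $c\ge1/4$. Indeed, there is no clash, so every candidate of positive confidence has the same string $v$. Then $d_{t,j}=-1$ if $v_j=0$, and $d_{t,j}\ge2$ if $v_j=1$. Since $\tilde a_t\le1+\eta$, equation \eqref{eq:p} gives \eqref{eq:target}. The last sentence of the lemma follows from \eqref{eq:target}.

We use induction on $t$. If $\gamma_t\ge1/4$, the first candidate works. So assume $\gamma_t<1/4$, which gives $b_t=0$.

We claim that $\gamma_s\ge3/4$ for every $s<t$, and prove this for $s=t-1,\dots,1$ in turn. For $k>t$, openness of level $t$ gives $8\ell|\gamma_k-\frac12|>2t-1\ge2s+1$. For $s<k\le t$, we already know that $8\ell|\gamma_k-\frac12|\ge2\ell\ge2s+1$. Hence $a_s=1$. From $o_t>-1$ we get
\[
\max_{k<t}\|r_k-p_k\|<3\cdot4^{-t-2},
\]
and so $o_s\ge2-3/4\ge1$. By the induction hypothesis, $\|p_s-w\|\le4\eta$ for a string $w$ valid at time $i_s$. Since $t\ge2$, we obtain $\|r_s-w\|\le3/256+4\eta<1/16$. Thus $\gamma_s\ge3/4$, as claimed.

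All digits $b_k$ are now Boolean, with $b_t=0$ and $b_s=1$ for $s<t$. Therefore $i_t-1=(b_\ell,\dots,b_1)$. If all these digits are zero, then the candidate with $k=\ell+1$ has confidence $1$. Otherwise let $k$ be the lowest index with $b_k=1$. Then $i_k=i_t-1$, so the candidate with index $k$ has confidence $\gamma_k>1/2$.
\end{proof}

\subsection{The Equations}

Put $K=2L/\eta$ and $\Lambda=(2L)^{\ell+1}$. Both have polynomial bit length. Define
\[
\psi(u,c)=\max(0,u-c)-\max(0,-u-c).
\]
This function is nondecreasing in $u$, and it vanishes when $|u|\le c$. If $c\le0$, its slope in $u$ is at least $1$ everywhere. For each level $t$ let
\[
\Phi_t(u)=u+\Lambda\sum_{g}\sum_{\sigma=\pm1}\psi\bigl(u,\ 4h-\sigma\,2^tK\,e_g(X)\bigr).
\]
Our map is
\begin{equation}\label{eq:G}
G(X)=\Bigl(h,\ \ \bigl(e_g(X)\bigr)_g,\ \ \bigl(\Phi_t(r_{t,j})-p_{t,j}\bigr)_{t,j}\Bigr),
\end{equation}
and the right-hand side is $(1,0,0)$. There is one coordinate for each variable.

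The map $G$ is ternary. Each $e_g$ is a minimum or a maximum of two linear forms. So each term of $\Phi_t$ has the shape $\max(0,\alpha,\beta)$ or $\max(0,\min(\alpha,\beta))$ for linear forms $\alpha,\beta$, and
\[
\max(0,\min(\alpha,\beta))=\max(0,\alpha)+\max(0,\beta)-\max(0,\alpha,\beta).
\]
This is the only place where we need a third choice.

The function $\Phi_t$ depends on $X$ only through $h$ and $e$, which are coordinates of $G(X)$. Put $c_t=4h-2^tK\|e\|$, and call level $t$ \emph{stiff} if $c_t\le0$. The properties of $\psi$ give the following.
\begin{itemize}
\item[(F1)] $\Phi_t$ has slope at least $1$ everywhere, and is the identity on $[-c_t,c_t]$.
\item[(F2)] If level $t$ is stiff, then $\Phi_t$ has slope at least $\Lambda$ everywhere, and all higher levels are stiff.
\item[(F3)] If $h=1$ and level $t$ is not stiff, then $X$ is accurate and $c_k>2$ for all $k<t$.
\end{itemize}
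For (F3), note that $2^tK\|e\|<4$. This gives $\|e\|<2/K=\eta/L$, and $2^kK\|e\|<2$ for $k<t$.

\subsection{Correctness}

\begin{lemma}\label{lem:zero}
If $G(X)=(1,0,0)$, then the strings exposed by $r$ contain a clash, or $r_1$ is a string valid at time $2^\ell-1$.
\end{lemma}
\begin{proof}
We have $h=1$ and $e=0$, so $p_{t,j}\in[0,1]$ and $c_t=4$. By (F1), $r_t=p_t$ for all $t$, and hence $o_t=2$. Suppose that no clash is exposed. We show that $\gamma_t=1$ for $t=\ell,\dots,1$. If this holds above level $t$, then $a_t=1$. By Lemma~\ref{lem:target}, $r_t=p_t$ is a string valid at time $i_t$, so $\gamma_t=1$. All digits $b_t$ therefore equal $1$, and $i_1=2^\ell-1$.
\end{proof}

\begin{lemma}\label{lem:collision}
Let $X\ne X'$ and $G(X)=G(X')$. Then $h=h'>0$, and the strings exposed by $r/h$ and $r'/h$ together contain a clash.
\end{lemma}
\begin{proof}
Primes refer to $X'$. The two points have the same $h$ and $e$, and thus the same functions $\Phi_t$. Since $h$, $r$ and $e$ determine $y$, we have $r\ne r'$. Put
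\[
\Delta_t=\|r_t-r'_t\|,\qquad \Delta_{>t}=\max_{k>t}\Delta_k,\qquad \Delta=\|r-r'\|>0,
\]
with $\Delta_{>\ell}=0$. Equality of the images gives
\begin{equation}\label{eq:diff}
\Phi_t(r_{t,j})-\Phi_t(r'_{t,j})=p_{t,j}-p'_{t,j}.
\end{equation}
At a stiff level, (F2) and the Lipschitz bound imply
\begin{equation}\label{eq:stiff}
\Delta_t\le L\Delta/\Lambda.
\end{equation}
If $h\le0$, then all levels are stiff, and \eqref{eq:stiff} contradicts $\Delta>0$. So $h>0$, and by homogeneity we may assume $h=1$. Suppose that the exposed strings contain no clash. We claim that every level $t$ that is not stiff satisfies
\begin{equation}\label{eq:soft}
\|p_t-p'_t\|\le2L\,\Delta_{>t}.
\end{equation}

Both points are accurate by (F3). If level $t$ is closed at both, then $p_t=p'_t$. So assume that it is open at $X$.

We first show that the wire $\tilde o_t$ has the same value at both points. Fix $k<t$ and $j$, and let $\xi=r_{k,j}-p_{k,j}$. Openness gives $|\xi|<1/10$. Hence $|r_{k,j}|\le2<c_k$, and so $\Phi_k(r_{k,j})=r_{k,j}$. By \eqref{eq:diff},
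\[
\Phi_k(r'_{k,j})=\xi+p'_{k,j}\in[-2,2].
\]
The function $\Phi_k$ is strictly increasing and is the identity on $[-2,2]$. Therefore $r'_{k,j}-p'_{k,j}=\xi$. The subcircuit for $o_t$ thus has the same inputs and the same errors at both points, and $\tilde o_t=\tilde o'_t$.

The wire $\tilde a_t$ depends only on the errors and on the registers above $t$. It follows that
\[
|\lambda_{t,j}-\lambda'_{t,j}|\le L\Delta_{>t}.
\]
We now apply Lemma~\ref{lem:target}, and distinguish three cases.
\begin{enumerate}
\item Level $t$ is closed at $X'$. Then $\lambda'_{t,j}=0$, and $|p_{t,j}-p'_{t,j}|\le\lambda_{t,j}\le L\Delta_{>t}$.
\item Level $t$ is open at $X'$ and $i_t=i'_t$. There is no clash, so both points expose the same string at level $t$. Hence $|p_{t,j}-p'_{t,j}|\le|\lambda_{t,j}-\lambda'_{t,j}|\le L\Delta_{>t}$.
\item Level $t$ is open at $X'$ and $i_t\ne i'_t$. Then $1=|b_k-b'_k|\le L\Delta_{>t}$ for some $k>t$. Hence $|p_{t,j}-p'_{t,j}|\le2\le2L\Delta_{>t}$.
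\end{enumerate}
This proves \eqref{eq:soft}. By (F1) and \eqref{eq:diff}, we get $\Delta_t\le2L\Delta_{>t}$ at every level that is not stiff. By (F2), these are the levels $1,\dots,s$ for some $0\le s\le\ell$. Iterating this bound and then using \eqref{eq:stiff} gives
\[
\Delta\le(2L)^{\ell}\Delta_{>s}\le(2L)^\ell L\Delta/\Lambda=\Delta/2,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One direction is Theorem~\ref{thm:member}. For the other, apply Lemma~\ref{lem:line}, build the map \eqref{eq:G}, and apply Lemma~\ref{lem:normal}. By Lemmas~\ref{lem:zero} and~\ref{lem:collision}, every answer yields a clash or a string valid at time $2^\ell-1$, and hence a solution of the \ueopl{} instance. If that instance has no violations, then no clash exists, and $G$ is injective by Lemma~\ref{lem:collision}. For $k>3$, repeat one of the matrices.
\end{proof}

\section{Consequences}\label{sec:cons}

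No reduction from USOs to the \plcp{} is known~\cite{Two}. With rewards on states, the corresponding reduction exists.

\begin{corollary}
The promise problems of finding the sink of a cube or grid USO, and of finding an $\alpha$-Ham Sandwich cut, reduce in polynomial time to the promise version of \bell{3}. The latter has no polynomial-time algorithm if indistinguishability obfuscation and one-way permutations exist.
\end{corollary}
\begin{proof}
The first three problems lie in \PUEOPL~\cite{FGMS,BM,CCM}. So does Sink-of-Verifiable-Line~\cite{HY,FGMS}, which has no polynomial-time algorithm under the stated assumptions~\cite{GPS}. Now apply Theorem~\ref{thm:main}.
\end{proof}

Borzechowski et al.~\cite{Two} show that finding a colorful tangent is equivalent to the \plcp, under a promise that allows points to be lifted individually. We instead lift each color class as a whole. An \emph{upper tangent} of some point sets is a non-vertical hyperplane that meets each set and has no point above it.

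\begin{corollary}\label{cor:tangent}
The following problem is \PUEOPL-complete. The input consists of sets $T_1,\dots,T_d\subset\Q^{d-1}$ of at most three points each, and heights $q_1,\dots,q_d$. It is promised that, for every choice of heights, the sets $T_i\times\{q_i\}$ have exactly one upper tangent. The task is to find it for the given heights.
\end{corollary}
\begin{proof}
The graph of $z\mapsto\langle x,z\rangle+s$ is an upper tangent exactly when $\min_{z\in T_i}(\langle x,z\rangle+s)=q_i$ for all $i$. This is an instance of \bell{3} in the variables $(x,s)$.

Conversely, given an instance of \bell{3}, let $T_i$ consist of the $i$-th rows of the three matrices $I-A^j$. Add the set $T_{n+1}=\{0\}$ at height $0$. For arbitrary heights, the tangent conditions read $s=q_{n+1}$ and $F(x)_i=q_i-s$. So the promise is preserved, and at the given heights we obtain $F(x)=q$.
\end{proof}

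A maximum of three linear forms is computed by two layers of rectified linear units. This gives one more consequence.

\begin{corollary}
Inverting a bijective ReLU network $\R^n\to\R^n$ with two hidden layers and no biases is \PUEOPL-hard.
\end{corollary}

\section{Open Questions}

\myparagraph{The P-LCP.}
Is the \plcp{} complete for \UEOPL? By Proposition~\ref{prop:plcp}, one would have to make the hard instances fully coherent. Our proof does not do this. It needs the penalty terms to see the true error of each gate. If every choice has its own reward, a gate and its penalty terms can be shifted independently.

\myparagraph{Two choices with a singular difference.}
The promise version of \bell{2}, with no condition on $A^1-A^2$, lies between the \plcp{} and \bell{3}. Is it equivalent to one of them?

\myparagraph{Further complete problems.}
A hardness proof for \UEOPL{} can now start from matrices rather than circuits. Does this help for the $\alpha$-Ham Sandwich problem?

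\end{document}
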